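\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{thmA}{Theorem 2.6}
\newtheorem*{thmB}{Theorem 3.4}
\newtheorem*{thmC}{Theorem 4.1}

\title{Oblateness and Moments of Inertia of Rotating Stars}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Self-gravitating fluids in uniform rotation are considered. Let $a$ be the largest distance of a figure of equilibrium from its axis, and $b$ the largest distance from its equatorial plane. The classical flattening problem asks whether $b<a$. We prove this for gaseous stars whose density is a convex function of the enthalpy, such as polytropes with $1<\gamma\le 2$ and white dwarfs. No symmetry, stability or slowness of rotation is assumed. In fact such a star is a union of balls centered on the equatorial plane. For an arbitrary density law, homogeneous liquids included, we prove that the axis of rotation is always the axis of greatest moment of inertia, and that $b<a$ if the figure has one plane of symmetry through the axis. The inequality $b<a$ is left open when the density law is not convex and there is no such plane.
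\end{abstract}

\section{Introduction and Results}

Let $\Omega\subset\mathbf R^3$ be a non-empty bounded open set with finitely many components $\Omega_j$. Let $\rho$ be a bounded density, positive in $\Omega$ and zero elsewhere. We write $x=(x',x_3)$ and take the gravitational constant to be $1$. For an angular velocity $\omega\ne0$ about the $x_3$-axis, consider the Newtonian and the effective potentials
$$
\Phi(x)=\int_\Omega\frac{\rho(y)}{|x-y|}\,dy,\qquad \psi(x)=\Phi(x)+\frac{\omega^2}{2}|x'|^2 .
$$
Both belong to $C^1(\mathbf R^3)$. We call $(\Omega,\rho)$ a \emph{figure of equilibrium} if there are constants $c_j$ and non-decreasing functions $f_j:(0,\infty)\to(0,\infty)$ such that
\begin{equation}\label{eq}
\psi>c_j\ \text{ and }\ \rho=f_j(\psi-c_j)\ \text{ in }\Omega_j,\qquad \psi=c_j\ \text{ on }\partial\Omega_j .
\end{equation}
This is the integrated form of the Euler--Poisson equation $\nabla P=\rho\nabla\psi$ for a barotropic fluid whose pressure $P$ is positive inside and zero on the surface. The quantity $\psi-c_j$ is the enthalpy. No regularity of $\partial\Omega$ is required. For existence theorems see \cite{Lic,AB,Li,Mc,SW2}.

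We put $f_j=0$ on $(-\infty,0]$ and call the figure a \emph{gaseous star} if every $f_j$ is convex on $\mathbf R$. Polytropes $P=C\rho^\gamma$ with $1<\gamma\le2$ are gaseous stars, since $f(t)=C't^{1/(\gamma-1)}$ for $t>0$. So are white dwarfs, for which $f(t)=C(t^2+2kt)^{3/2}$ with $k>0$. A homogeneous liquid, where $f$ is constant on $(0,\infty)$, is not.

By a theorem of Lichtenstein \cite{Lic}, every figure is symmetric about a plane perpendicular to the axis (see Lemma 2.2). We take this \emph{equatorial plane} to be $\Pi=\{x_3=0\}$ and set
$$
a=\sup_{x\in\Omega}|x'|,\qquad b=\sup_{x\in\Omega}x_3,\qquad I(e)=\int_\Omega\rho\,\big(|x|^2-(e\cdot x)^2\big)\,dx\quad(|e|=1).
$$
Since Newton, rotation has been expected to flatten a fluid mass (see \cite{Ch}). There are two ways to make this precise:
\begin{itemize}
\item[(Q1)] Is the axis of rotation always the axis of greatest moment of inertia?
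\item[(Q2)] Is $b<a$ always true?
\end{itemize}
The second question is the flattening problem (\emph{Abplattungsproblem}) studied in \cite{Ma,Ni1,Ni2}.

In \S2 we answer (Q1) completely:

\begin{thmA}
For every figure of equilibrium, the center of mass is the origin and $I(e)<I(e_3)$ for all unit vectors $e\neq\pm e_3$.
\end{thmA}

In \S3 we answer (Q2) for all gaseous stars, in a stronger form. Let $d$ be the radius of a largest open disc contained in $\Omega\cap\Pi$.

\begin{thmB}
Every gaseous star is a union of open balls centered on $\Pi$, and $b<d\le a$.
\end{thmB}

In \S4 we return to general density laws:

\begin{thmC}
If a figure of equilibrium is symmetric about the plane $x_1=0$, then $b<\sup_\Omega x_1\le a$.
\end{thmC}

This covers all axisymmetric figures, including rings, as well as the Jacobi ellipsoids and the pear-shaped figures. It also shows that Huygens' value of the flattening is a lower bound for connected axisymmetric figures meeting the axis, at every angular velocity (Corollary 4.2). The bound $b/a<1$ cannot be improved, because $b/a\to1$ along the slowly rotating families. We do not settle (Q2) for liquids, or other non-convex laws, without a plane of symmetry through the axis. This case is stated as Conjecture 1.

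Let us compare these results with earlier work. For homogeneous liquids, Mazurkiewicz \cite{Ma} showed that $b/a$ is bounded by an absolute constant, and Nikliborc \cite{Ni1} obtained $b/a<10$. The constant was lowered afterwards (see \cite{Ni2}), but to our knowledge not to $1$. For compressible stars, Friedman and Turkington \cite{FT} estimated the oblateness of axisymmetric variational solutions for large angular momentum. Jang and Makino \cite{JM} and Strauss and Wu \cite[Theorem 4.2]{SW1} proved oblateness for slowly rotating axisymmetric perturbations of a spherical star. The conclusion of Theorem 2.6 is classical as a necessary condition for secular stability (see \cite{Po}). Here it follows from equilibrium alone. All three proofs use the positivity of the vertical gravity $-\partial_3\Phi$ above $\Pi$ to control the derivatives of $\Phi$ along rotations about horizontal lines.

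\section{Moments of inertia of figures of equilibrium}

In \S2.1 we derive an integral equation for the normals of the level surfaces of $\psi$. In \S2.2 we apply it to (Q1).

\subsection{The equatorial plane and a positive integral operator}

We begin with an example showing which quantity to study.

\begin{example}[The ellipsoid]
Let $\partial\Omega=\{\sum x_i^2/a_i^2=1\}$. The normal line at a point with $x_3>0$ meets $\Pi$ at the point with coordinates
$$
\xi_i=(1-a_3^2/a_i^2)\,x_i\qquad(i=1,2).
$$
Thus $a_3<a_i$ exactly when $\xi_i$ has the sign of $x_i$.
\end{example}

Put $H=\{x_3>0\}$ and $\bar x=(x',-x_3)$. The Green function of $H$ is
\begin{equation}\label{green}
G(x,y)=\frac1{|x-y|}-\frac1{|\bar x-y|}=\frac{4x_3y_3}{|x-y|\,|\bar x-y|\,(|x-y|+|\bar x-y|)}\ \ge\ \frac{2x_3y_3}{|\bar x-y|^3}.
\end{equation}
It is symmetric, and for fixed $x_3,y_3$ it is a decreasing function of $|x'-y'|$.

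The next lemma is Lichtenstein's theorem. To have it under the hypothesis \eqref{eq}, we include a proof by moving planes in integral form (cf.\ \cite{CLO}).

\begin{lemma}
After a vertical translation, $\rho$ is even in $x_3$ and non-increasing in $|x_3|$. If $x\in\Omega_j$, the segment from $x$ to $\bar x$ lies in $\Omega_j$.
\end{lemma}

\begin{proof}
Write $x^\lambda=(x',2\lambda-x_3)$. Call $\lambda$ \emph{good} if $\Phi(x^\lambda)\ge\Phi(x)$ for all $x\in\Omega$ with $x_3>\lambda$. The good numbers form a closed set containing all large numbers.

Suppose that every $\mu\ge\lambda$ is good, and let $x\in\Omega_j$ with $x_3>\lambda$. Then $\psi(x^\mu)\ge\psi(x)>c_j$ for $\lambda\le\mu\le x_3$. So the segment formed by these points does not meet $\partial\Omega_j$, and
\begin{equation}\label{mp}
x^\mu\in\Omega_j,\qquad \rho(x^\mu)\ge\rho(x)\qquad(\lambda\le\mu\le x_3).
\end{equation}
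Since $\Omega$ is bounded, there is a least such $\lambda$. We translate it to $0$. Then $\rho(\bar y)-\rho(y)\ge0$ in $H$, and
$$
\Phi(\bar x)-\Phi(x)=\int_HG(x,y)\,\big(\rho(\bar y)-\rho(y)\big)\,dy\qquad(x\in H).
$$
Assume that $\rho(\bar y)>\rho(y)$ on a set of positive measure. By \eqref{green}, the continuous function
$$
A(x',\lambda,t)=-\int_{-1}^1\partial_3\Phi(x',\lambda+st)\,ds
$$
is positive for $\lambda=0$ and all $x'\in\mathbf R^2$, $t\ge0$. Moreover
$$
\Phi(x^\lambda)-\Phi(x)=(x_3-\lambda)A(x',\lambda,x_3-\lambda).
$$
By compactness every $\lambda$ near $0$ is good, which contradicts minimality. Hence $\rho(\bar y)=\rho(y)$ almost everywhere, and $\Pi$ contains the center of mass.

The same procedure started from below also stops at the plane through the center of mass. The lemma follows from \eqref{mp} and its counterpart from below.
\end{proof}

In $H$ we define
$$
v=-\partial_3\Phi=-\partial_3\psi,\qquad \sigma=-\partial_3\rho .
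$$
By Lemma 2.2, the distribution $\sigma$ is a non-zero positive measure carried by $\overline\Omega\cap H$. It satisfies $\sigma(E\times(0,\infty))\le\|\rho\|_\infty|E|$ for Borel sets $E\subset\mathbf R^2$. In particular $\sigma$ is finite, and vertical planes are $\sigma$-null.

\begin{lemma}
Let $X$ be $-\partial_3$ or $x_3\partial_1-x_1\partial_3$. Suppose that $X\rho=\eta\sigma$ in $H$ for a bounded Borel function $\eta$. Then
\begin{equation}\label{parts}
\int_Hg\,\eta\,d\sigma=-\int_H\rho\,Xg\,dx
\end{equation}
for every $g\in C^\infty(\mathbf R^3)$ vanishing on $\Pi$, and
\begin{equation}\label{rep}
X\Phi(x)=\int_HG(x,y)\,\eta(y)\,d\sigma(y)\quad\text{for every }x\in H .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi_\epsilon(x_3)$ be a smooth cut-off with $\chi_\epsilon=0$ for $x_3<\epsilon$, $\chi_\epsilon=1$ for $x_3>2\epsilon$ and $|\chi_\epsilon'|\le2/\epsilon$. As $X$ is divergence free and $\Omega$ is bounded, \eqref{parts} holds for $\chi_\epsilon g$. The term $\rho\,g\,X\chi_\epsilon$ is uniformly bounded and supported in a set of measure $O(\epsilon)$. Letting $\epsilon\to0$ gives \eqref{parts}.

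Let $\varphi\in C_c^\infty(H)$, and let $g$ be the Newtonian potential of the odd extension of $\varphi$. Then $g$ is smooth and odd, and $g(y)=\int_HG(x,y)\varphi(x)\,dx$ in $H$. The field $X$ generates rigid motions, so it commutes with the Newtonian potential. It also exchanges even and odd functions of $x_3$. Therefore
$$
\int_H\varphi\,X\Phi\,dx=-\int_H\rho\,Xg\,dx=\int_Hg\,\eta\,d\sigma ,
$$
and \eqref{rep} holds almost everywhere.

The Green potential of a finite positive measure is superharmonic. Its value at each point is thus the limit of its means over small balls. Since $v$ is continuous, the case $X=-\partial_3$, $\eta=1$ of \eqref{rep} holds everywhere. For general $\eta$, the potentials of the positive and negative parts of $\eta\sigma$ are then finite everywhere, and the same argument applies.
\end{proof}

In particular, by \eqref{green},
\begin{equation}\label{v}
v(x)=\int_HG(x,y)\,d\sigma(y),\qquad v\ge\kappa x_3\ \text{ on each bounded subset of }H,
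\end{equation}
where $\kappa>0$ depends on the subset. This lets us describe $\rho$ across the free surface.

\begin{lemma}
Every $x\in\overline{\Omega_j}\cap H$ has a neighborhood $U$ with
$$
U\cap\Omega=U\cap\Omega_j=U\cap\{\psi>c_j\}.
$$
Hence $\rho=f_j(\psi-c_j)$ in $U$.
\end{lemma}

\begin{proof}
We may assume $x\in\partial\Omega_j$. Since $\partial_3\psi(x)<0$, there is a small vertical cylinder $U\subset H$ about $x$ in which $U^+=U\cap\{\psi>c_j\}$ is the part below a $C^1$ graph. The connected set $U^+$ meets $\Omega_j$ and misses $\partial\Omega_j$, so $U^+\subset\Omega_j$. A point of $U\setminus U^+$ is not in $\Omega_j$. It lies vertically above a point of $U^+$, so by Lemma 2.2 it is in no other component either.
\end{proof}

The line through $x\in H$ in the direction $\nabla\psi(x)$ meets $\Pi$ at $(\xi(x),0)$, where
$$
\xi=(\xi_1,\xi_2)=x'+\frac{x_3}{v}\,(\partial_1\psi,\partial_2\psi).
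$$
By \eqref{v}, $\xi$ is continuous in $H$ and bounded on bounded sets.

\begin{proposition}
For $L=x_3\partial_1-x_1\partial_3$ we have $L\psi=\xi_1v$ and $L\rho=\xi_1\sigma$ in $H$. Moreover
\begin{equation}\label{main}
v(x)\,\xi_1(x)-\int_HG(x,y)\,\xi_1(y)\,d\sigma(y)=\omega^2x_1x_3\qquad(x\in H).
\end{equation}
\end{proposition}

\begin{proof}
The first identity is the definition of $\xi_1$. It suffices to prove the second in a neighborhood $U$ from Lemma 2.4, where $\rho=F(\psi)$ with $F$ non-decreasing. Let $F_k$ be mollifications of $F$. The level sets of $\psi$ in $H$ have Lebesgue measure zero, and $F$ has at most countably many jumps. So $F_k(\psi)\to\rho$ boundedly and almost everywhere. The positive measures $-\partial_3[F_k(\psi)]=F_k'(\psi)v$ tend to $\sigma$ as distributions, hence also against continuous functions of compact support. Passing to the limit in $L[F_k(\psi)]=\xi_1F_k'(\psi)v$ gives $L\rho=\xi_1\sigma$.

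Finally $L\psi=L\Phi+\omega^2x_1x_3$, and \eqref{main} follows from \eqref{rep}.
\end{proof}

\subsection{The axis of rotation}

By \eqref{v}, the operator $\eta\mapsto v^{-1}\int G(\cdot,y)\eta(y)\,d\sigma(y)$ has a positive kernel and fixes the constants. We can therefore complete a square in \eqref{main}. This is the familiar ground state representation (see \cite{FLS} for non-local operators).

\begin{theorem}
For every figure of equilibrium, the center of mass is the origin and $I(e)<I(e_3)$ for all unit vectors $e\neq\pm e_3$. More precisely, for a unit vector $n\in\mathbf R^2$,
\begin{equation}\label{square}
\omega^2\big\{I(e_3)-I((n,0))\big\}=\int_H\!\int_HG(x,y)\,\big|n\cdot(\xi(x)-\xi(y))\big|^2\,d\sigma(x)\,d\sigma(y)>0 .
\end{equation}
\end{theorem}

\begin{proof}
A rotation about the $x_3$-axis preserves \eqref{eq}, so we may take $n=(1,0)$. All integrals below converge absolutely, because $\xi_1$ is bounded on $\overline\Omega\cap H$ and $\iint G\,d\sigma\,d\sigma=\int v\,d\sigma<\infty$. By \eqref{v}, equation \eqref{main} reads
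\begin{equation}\label{main2}
\int_HG(x,y)\,\big(\xi_1(x)-\xi_1(y)\big)\,d\sigma(y)=\omega^2x_1x_3 .
\end{equation}
Integrate this with respect to $\sigma$. The left side vanishes by antisymmetry, and by \eqref{parts} the right side is $\omega^2\int_H\rho\,x_1\,dx$. Since $n$ is arbitrary and $\rho$ is even in $x_3$, the center of mass is the origin.

Next integrate \eqref{main2} with respect to $\xi_1\sigma$. Using the symmetry of $G$, and \eqref{parts} with $X=L$ and $g=x_1x_3$, we get
\begin{align*}
\frac12\int_H\!\int_HG(x,y)\,|\xi_1(x)-\xi_1(y)|^2\,d\sigma\,d\sigma
&=\omega^2\int_Hx_1x_3\,\xi_1\,d\sigma\\
&=\omega^2\int_H\rho\,(x_1^2-x_3^2)\,dx=\frac{\omega^2}2\big\{I(e_3)-I(e_1)\big\}.
\end{align*}
If this vanished, $\xi_1$ would be constant $\sigma$-almost everywhere. Then \eqref{main2} would give $x_1x_3=0$ $\sigma$-almost everywhere. This is impossible, since $\sigma\ne0$ and $\{x_1=0\}$ is $\sigma$-null. So \eqref{square} holds.

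Finally $\int\rho\,x_3x'\,dx=0$ by evenness. For $e=(n\sin\theta,\cos\theta)$ it follows that $I(e_3)-I(e)=\sin^2\theta\,\{I(e_3)-I((n,0))\}$.
\end{proof}

\begin{remark}
Let $M$ be the total mass. The zonal quadrupole coefficient of the exterior potential is $J_2=\{2I(e_3)-I(e_1)-I(e_2)\}/(2Ma^2)$. Theorem 2.6 shows that $J_2>0$ for every figure of equilibrium.
\end{remark}

\section{Shapes of gaseous stars}

In \S3 every $f_j$ is convex. This allows us to differentiate \eqref{eq} a second time and to obtain pointwise information.

\subsection{Convexity of the potential on spheres}

Let $S$ be the sphere with center $(p,0)\in\Pi$ and radius $R$. We say that a function $u$ is \emph{convex on $S$} if
$$
x'\mapsto u\big(x',\sqrt{R^2-|x'-p|^2}\,\big)
$$
is convex on the disc $|x'-p|\le R$.

\begin{example}[A point mass]
Let $y\in\Pi\setminus S$. On $S$, the function $|x-y|^2$ is affine in $x'$. Hence $1/|x-y|$ is convex on $S$.
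\end{example}

For a pair of equal masses at $y$ and $\bar y$ this fails when $y\in H$ is close enough to a fixed point of $S\cap H$. So the equilibrium condition is needed to extend the example to $\Phi$.

Fix $\lambda\in\mathbf R$, put $s=x_1-\lambda$, and define in $H$
\begin{gather*}
D=\partial_1-\frac s{x_3}\,\partial_3,\\
T=x_3^2D^2=x_3^2\partial_1^2-2sx_3\partial_1\partial_3+s^2\partial_3^2-\frac{s^2+x_3^2}{x_3}\,\partial_3 .
\end{gather*}
On each semicircle $\{x_2=\text{const},\ s^2+x_3^2=\text{const}\}$, the operator $D$ is differentiation with respect to $x_1$.

\begin{lemma}
On distributions in $H$ we have $\ T\Delta=(\Delta-2x_3^{-2})\,T$.
\end{lemma}

\begin{proof}
Let $B=x_3^{-1}\partial_3$ and $\Delta_m=\Delta+mB$, so that $D=\partial_1-sB$. Direct differentiation gives $B\Delta_m=\Delta_{m+2}B$. Hence
$$
\Delta_{m+2}D=(\partial_1\Delta_m+2B\partial_1)-(s\,\Delta_{m+2}B+2\partial_1B)=D\Delta_m .
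$$
Thus $D^2\Delta=\Delta_4D^2$. It remains to note that $x_3^2\,\Delta_4h=(\Delta-2x_3^{-2})(x_3^2h)$.
\end{proof}

\begin{proposition}
The potential $\Phi$ of a gaseous star is convex on every sphere centered on $\Pi$.
\end{proposition}

\begin{proof}
It is enough to prove that $w=T\Phi\ge0$ in $H$ for every $\lambda$. This gives convexity along all chords of the disc parallel to the $x_1$-axis. The other directions follow by rotating the star about its axis.

\emph{Step 1: bounds for $w$.} Each $f_j$ is locally Lipschitz with $f_j(0)=0$. By \eqref{eq}, $\rho$ is Lipschitz on $\mathbf R^3$, and so $\Phi\in C^2(\mathbf R^3)$. Since $v=0$ on $\Pi$, the quotient $v/x_3$ is bounded on bounded sets. As $|x|\to\infty$, both $\nabla^2\Phi$ and $v/x_3$ are $O(|x|^{-3})$; for the latter we use \eqref{green} and \eqref{v}. Hence $w$ is continuous and bounded in $H$, and $w\to0$ at infinity.

\emph{Step 2: a differential inequality.} Let $V=4\pi f_j'(\psi-c_j)$ in $\Omega_j$, with right derivatives, and $V=0$ outside $\Omega$. Then $V$ is bounded and non-negative.

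In a neighborhood from Lemma 2.4 we have $\rho=F(\psi)$ with $F$ convex. The mollifications $F_k$ are convex, so
$$
T[F_k(\psi)]=F_k'(\psi)\,T\psi+x_3^2F_k''(\psi)(D\psi)^2\ \ge\ F_k'(\psi)\,T\psi .
$$
The level sets of $\psi$ in $H$ are null, so $4\pi F_k'(\psi)\to V$ boundedly and almost everywhere. In the limit,
$$
4\pi T\rho\ge V\,T\psi,\qquad 4\pi\sigma=Vv
$$
as distributions. Both relations are trivial in $H\setminus\overline\Omega$, so they hold in all of $H$. Now $-\Delta\Phi=4\pi\rho$ and $T\psi=w+\omega^2x_3^2\ge w$. With $\mathcal L=-\Delta+2x_3^{-2}-V$, Lemma 3.2 gives
\begin{equation}\label{ineq}
\mathcal Lw\ge0,\qquad \mathcal Lv=2x_3^{-2}\,v\qquad\text{in }H .
\end{equation}

\emph{Step 3: a barrier.} For $\epsilon>0$ let $q=v+\epsilon(1+x_3^{-1})$. Since $(-\Delta+2x_3^{-2})x_3^{-1}=0$,
$$
\mathcal Lq=\frac{2v}{x_3^2}+\frac{2\epsilon}{x_3^2}-\epsilon V\,\frac{x_3+1}{x_3}.
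$$
On $\Omega\cap H$ we have $v\ge\kappa x_3$ and $x_3\le b$, and elsewhere $V=0$. Choose $\epsilon$ with $\epsilon\|V\|_\infty(b+1)\le2\kappa$. Then
\begin{equation}\label{bar}
\mathcal Lq\ge2\epsilon\,x_3^{-2}\qquad\text{in }H .
\end{equation}

\emph{Step 4: comparison.} By Step 1, $w/q\to0$ as $x_3\to0$ and as $|x|\to\infty$. Suppose that $w$ is negative somewhere. Then $-w/q$ attains a maximum $m>0$ at some $x_0\in H$. The continuous function $z=w+mq$ is non-negative and vanishes at $x_0$. By \eqref{ineq}, \eqref{bar} and $Vz\ge0$,
$$
-\Delta z\ge2x_3^{-2}(m\epsilon-z).
$$
Near $x_0$ the right side exceeds some constant $\delta>0$. So $z+\delta|x-x_0|^2/6$ is superharmonic near $x_0$ and has a strict minimum there. This is a contradiction.
\end{proof}

\subsection{Inscribed balls and the flattening}

\begin{theorem}
Every gaseous star is a union of open balls centered on $\Pi$, and $b<d\le a$. More precisely, for $x\in\partial\Omega_j\cap H$ let $B_x$ be the open ball with center $(\xi(x),0)$ whose boundary passes through $x$. Then
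\begin{equation}\label{ball}
\overline{B_x}\setminus\{x,\bar x\}\subset\Omega_j .
\end{equation}
\end{theorem}

\begin{proof}
The vector $\nabla\psi(x)$ is normal to $\partial B_x$, so $x$ is a critical point of the restriction of $\psi$ to this sphere. By Proposition 3.3, $\psi(y)-\omega^2|y'|^2/2$ is convex on $\partial B_x$. Therefore
$$
\psi(y)\ge c_j+\frac{\omega^2}2|y'-x'|^2
$$
on the upper half of $\partial B_x$, and by evenness on the lower half. Also $\psi$ is strictly decreasing in $|y_3|$ by \eqref{v}. It follows that $\psi>c_j$ on $\overline{B_x}\setminus\{x,\bar x\}$. This connected set misses $\partial\Omega_j$. It has points arbitrarily near $x$, so it meets $\Omega_j$ by Lemma 2.4. This proves \eqref{ball}.

By Lemma 2.2, every point of $\Omega_j$ lies on the open segment between some $x\in\partial\Omega_j\cap H$ and $\bar x$. That segment is contained in $B_x$. Hence $\Omega$ is the union of the balls $B_x$.

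Finally take $x\in\partial\Omega$ with $x_3=b$. The radius of $B_x$ is at least $b$, and the closed disc $\overline{B_x}\cap\Pi$ lies in the open set $\Omega$. Thus $b<d$. The inequality $d\le a$ is clear.
\end{proof}

\begin{remark}
The argument applies to each component separately. So each member of a gaseous binary is flattened, and the vertical thickness of a gaseous ring is less than its radial width. A similar description by discs centered on a line was found by Gustafsson and Sakai \cite{GS} for a planar obstacle problem.
\end{remark}

\section{Liquids and general density laws}

If $f_j$ is not convex, the term with $F_k''$ in Step 2 above has no sign. Equation \eqref{main} remains valid, however, and one more reflection makes it yield a pointwise inequality.

\subsection{Figures with a plane of symmetry through the axis}

\begin{theorem}
If a figure of equilibrium is symmetric about the plane $x_1=0$, that is, if $\rho$ is even in $x_1$, then $b<\sup_\Omega x_1\le a$. Moreover $\Omega\subset\{|x|<a\}$ and
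\begin{equation}\label{rot}
x_3\partial_1\Phi-x_1\partial_3\Phi\ge0\qquad\text{in }Q=\{x_1>0,\ x_3>0\}.
\end{equation}
\end{theorem}

\begin{proof}
Put $y^*=(-y_1,y_2,y_3)$ and $G_Q(x,y)=G(x,y)-G(x,y^*)$. By the monotonicity noted after \eqref{green}, $0\le G_Q\le G$ on $Q\times Q$. The measure $\sigma$ is even in $x_1$ and $\xi_1$ is odd. So \eqref{main} becomes
$$
v(x)\,\xi_1(x)-\int_QG_Q(x,y)\,\xi_1(y)\,d\sigma(y)=\omega^2x_1x_3\qquad(x\in Q).
$$
Let $\eta=\max(-\xi_1,0)$ and integrate over $Q$ with respect to $\eta\sigma$. This gives
$$
\omega^2\int_Qx_1x_3\,\eta\,d\sigma\le-\int_Qv\,\eta^2\,d\sigma+\int_Q\!\int_QG(x,y)\,\eta(x)\eta(y)\,d\sigma\,d\sigma\le0 .
$$
The last step uses $2\eta(x)\eta(y)\le\eta(x)^2+\eta(y)^2$ and \eqref{v}. Hence $\xi_1\ge0$ $\sigma$-almost everywhere in $Q$. By \eqref{rep},
$$
L\Phi(x)=\int_QG_Q(x,y)\,\xi_1(y)\,d\sigma(y)\ge0\qquad(x\in Q).
$$
This is \eqref{rot}, and it implies $L\psi\ge\omega^2x_1x_3>0$ in $Q$.

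Let $x\in\overline{\Omega_j}$ with $x_1\ge0$ and $x_3>0$. The integral curve of $L$ from $x$ is a circular arc, which reaches $\Pi$ at $\hat x=(\sqrt{x_1^2+x_3^2},\,x_2,\,0)$. Along this arc $\psi$ increases strictly, so $\psi>c_j$ after the initial point. By Lemma 2.4 the arc enters $\Omega_j$, and it cannot leave $\Omega_j$ afterwards. Thus $\hat x\in\Omega_j$. Since $\Omega$ is open, $x_3\le\hat x_1<\sup_\Omega x_1$ and $|x|=|\hat x|<a$. By symmetry, the height $b$ is attained at such a point $x$, and the theorem follows.
\end{proof}

\begin{corollary}
Let a connected axisymmetric figure of mass $M$ meet its axis in the interval $|x_3|<b_0$, where $b_0>0$. Then
$$
\frac{a-b_0}{b_0}>\frac{\omega^2a^3}{2M}.
$$
\end{corollary}

\begin{proof}
By \eqref{rot} and axial symmetry, on each sphere $|x|=R$ the potential $\Phi$ is smallest at the poles and largest on the equator. Its mean over this sphere is $\int\rho(y)/\max(R,|y|)\,dy$. By Theorem 4.1, all the mass lies in $|y|<a$ and some of it lies in $|y|>b_0$. Hence
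$$
\Phi(0,0,b_0)<M/b_0,\qquad \Phi(a,0,0)\ge M/a .
$$
Both points belong to $\partial\Omega$, so $\psi$ has the same value at them. This gives $\omega^2a^2/2<M/b_0-M/a$.
\end{proof}

In the model of Huygens and Roche, where all the mass is placed at the center, the two sides in Corollary 4.2 are equal.

\begin{remark}
Theorem 4.1 also holds for differential rotation. Let $\omega(r)$ be continuous and nowhere zero on $[0,\infty)$, and replace $\omega^2|x'|^2/2$ by $\int_0^{|x'|}r\,\omega(r)^2\,dr$ in the definition of $\psi$. The proofs in \S2.1 and of Theorem 4.1 are unchanged, except that $\omega^2x_1x_3$ becomes $\omega(|x'|)^2x_1x_3$.
\end{remark}

\subsection{The remaining case}

Theorem 2.6 gives $\int\rho\,x_3^2\,dx<\int\rho\,(n\cdot x')^2\,dx$ for every figure and every horizontal direction $n$. Together with Theorems 3.4 and 4.1, this supports the following statement, which we have not proved.

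\begin{conjecture}
The inequality $b<a$ also holds for figures with a non-convex density law, in particular for homogeneous liquids, that have no plane of symmetry through the axis.
\end{conjecture}

\section{Conclusion}

Every uniformly rotating figure of equilibrium turns about its axis of greatest moment of inertia. Every gaseous star, and every figure with a plane of symmetry through the axis, satisfies $b<a$. For gaseous stars this follows from the convexity of the potential on spheres centered on the equatorial plane. A substitute for this convexity in the case of liquids is still missing.

\end{document}
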